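\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{assu}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Zb}{\overline{\mathbb{Z}}_p}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Sel}{\mathrm{Sel}}
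\newcommand{\Fitt}{\mathrm{Fitt}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}
\title[BSD over abelian extensions of imaginary quadratic fields]{The Birch and Swinnerton-Dyer formula over abelian extensions of imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ and $L$ an abelian extension of an imaginary quadratic field. At a good ordinary prime $p\geq5$, under explicit hypotheses, we prove that the equivariant $L$-value of $E$ generates the Fitting ideal of the dual Selmer group of $E$ over $L$. No self-duality is required of the twists. We deduce that a twisted $L$-value vanishes exactly when the corresponding Selmer group is infinite, and we obtain the $p$-part of the Birch and Swinnerton-Dyer formula for $E/L$ in rank zero. The proof uses no Euler system for $E$. One divisibility comes from Eisenstein congruences on $\mathrm{U}(2,2)$, and norm relations at Kolyvagin primes force it to be an equality.
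\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
This article concerns the exact relation between the twisted $L$-values of an elliptic curve $E/\Q$ and its Selmer groups.
Following Kurihara \cite{Ku}, Kim and Nakamura \cite{KN} deduce Kato's main conjecture and the $p$-part of the Birch and Swinnerton-Dyer formula from the non-vanishing modulo $p$ of a leading term of a Mazur--Tate element at a product of Kolyvagin primes.
Over $\Q$ much more is now available. See \cite{SU}, \cite{BCS}, \cite{CLW} for the main conjecture, and the preprint \cite{OA} for the full formula in rank at most one.

The next fields to consider are the abelian extensions $L$ of an imaginary quadratic field $K$.
If $L(E/K,\chi,1)\neq0$ for a character $\chi$ of $\mathrm{Gal}(L/K)$, Euler systems bound the corresponding Selmer group from above. This is due to Kato \cite{Ka} for Dirichlet characters, to Bertolini--Darmon \cite{BD} for anticyclotomic characters, and to Kings--Loeffler--Zerbes \cite{KLZ}, after \cite{BDR}, for general ones.
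To our knowledge, the exact formula has been established for non-CM curves only when the twist is self-dual modulo $p$, and most characters of a ray class group are not of this kind.
We treat all of them.

The leading terms at Kolyvagin primes enter in a new way. In \cite{KN} they show that an upper bound given by an Euler system is sharp. Here they show that a \emph{lower} bound given by Eisenstein congruences is sharp, so an Euler system for $E$ is not needed.

\subsection{Working assumptions and Mazur--Tate elements}
Let $N$ be the conductor of $E$, $\Delta_E$ its minimal discriminant, $f$ its newform, $\Omega_E^\pm$ its N\'eron periods, and $T$ its $p$-adic Tate module. Let $L/K$ be finite abelian with group $G$.

\begin{assu}[Working assumptions]\label{assu} $ $
\begin{enumerate}
\item The prime $p\geq5$ splits in $K$ and is unramified in $L$. The curve $E$ has good ordinary reduction at $p$, and its reduction has no point of order $p$ over the residue fields of $L$ above $p$.
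\item The representation $\overline\rho:G_\Q\to\mathrm{Aut}(E[p])$ is surjective.
\item We have $p\nmid\ord_\ell(\Delta_E)$ at each prime $\ell$ of multiplicative reduction. The primes of additive reduction are unramified in $L/\Q$.
\end{enumerate}
\end{assu}

Fix an isomorphism $\mathbb{C}\simeq\overline\Q_p$, with $\ord_p(p)=1$. The words \emph{integral} and \emph{unit} refer to $\Zb$. Galois characters are viewed as characters of ideals and ideles through the arithmetic Frobenius $\Fr$. We write $\epsilon$ for the quadratic character of $K$ and $c$ for complex conjugation.

Let $\Sigma$ be a finite set of primes of $K$, none above $p$, containing those which divide $N$ or ramify in $L$. A superscript $\Sigma$ indicates that the Euler factors at $\Sigma$ are removed. The \textbf{Mazur--Tate element} $\theta=\theta^\Sigma_{L}\in\overline\Q_p[G]$ is defined by
$$\chi(\theta)=\frac{L^\Sigma(E/K,\chi,1)}{\Omega_E^+\Omega_E^-}\qquad\text{for every character $\chi$ of $G$.}$$
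It lies in $\Zb[G]$ (Lemma \ref{lem:integral}).

\subsection{The main conjecture \`a la Mazur--Tate}
Let $\Sel^\Sigma(E/L)$ be the $p^\infty$-Selmer group with no local condition above $\Sigma$. Give its Pontryagin dual the contragredient action of $G$. The following statement is a form of the equivariant Tamagawa number conjecture. It sharpens to an equality the analogue over $K$ of the weak main conjecture of \cite{MT}.

\begin{conj}\label{conj}
Under Assumption \ref{assu}, $\Fitt_{\Z_p[G]}\big(\Sel^\Sigma(E/L)^\vee\big)\cdot\Zb[G]=\theta\cdot\Zb[G]$.
\end{conj}

\subsection{Main Theorems}
\begin{thm}[The main conjecture]\label{thm:main}
Conjecture \ref{conj} is true.
\end{thm}

\begin{thm}[The $p$-part of the BSD formula]\label{thm:bsd}
Suppose that Assumption \ref{assu} holds.
\begin{enumerate}
\item For a character $\chi$ of $G$, we have $L(E/K,\chi,1)\neq0$ if and only if $\chi$ does not occur in $\Sel_{p^\infty}(E/L)^\vee\otimes\overline\Q_p$.
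\item If $L(E/L,1)\neq0$, then, with $c_w$ the Tamagawa numbers of $E/L$,
$$\ord_p\left(\frac{L(E/L,1)}{(\Omega_E^+\Omega_E^-)^{[L:K]}}\right)=\ord_p\Big(\#\mathrm{Sha}(E/L)[p^\infty]\cdot\prod_w c_w\Big).$$
This is the $p$-part of the Birch and Swinnerton-Dyer formula for $E/L$.
\end{enumerate}
\end{thm}

\begin{rem} $ $
\begin{enumerate}
\item The field $L$ need not be a CM field or Galois over $\Q$, and $p$ may divide $[L:K]$. Theorem \ref{thm:main} has no hypothesis on ranks or $\mu$-invariants.
\item We do not treat supersingular or bad reduction at $p$ itself, nor fields ramified at $p$. In particular, the additive primes $p$ of \cite{KN} are not covered.
\item In \S\ref{sec:fourier} and \S\ref{sec:eis} we show that $\theta$ divides the Fitting ideal. The framework is that of Skinner--Urban \cite{SU}, with group ring coefficients as in \cite{DK}. The main difficulty is to show that the normalized Eisenstein series is non-zero modulo $p$, and this is where \cite{SU} uses self-duality. We use instead modular units evaluated at supersingular points, a device borrowed from \cite{DHRV}.
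\item In \S\ref{sec:main} we enlarge $L$ so that the quotient of the two sides is a unit at one character. Norm relations are used to improve results on Euler systems and Stickelberger elements in \cite{DKS} and \cite{SK}. We have not seen them used to deduce an upper bound from a lower bound.
\item We quote the Tamagawa number conjectures for Tate motives and for elliptic units (Theorems \ref{thm:tate} and \ref{thm:units}), whose proofs do use Euler systems of units.
\end{enumerate}
\end{rem}

It suffices to work in one local factor $R$ of $\Zb[G]$. It corresponds to a character $\chi_0$ of order prime to $p$. Let $\bchi:G\to R^\times$ be the tautological character. For a character $\chi$ of $G$, let $\chi_\Q$ be the even Dirichlet character $n\mapsto\chi(n\cO_K)$. When a Noetherian ring is needed, we replace $\Zb$ by the integers of a large finite extension of $\Q_p$.

\section{Computing a Fourier coefficient}\label{sec:fourier}
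In this section we construct a Hermitian Eisenstein series with integral constant terms and with one Fourier coefficient whose denominator is exactly a product of $L$-values.

\subsection{Forms of large weight}\label{ss:g}
Let $g=\sum a(n)q^n\in S_k(\Gamma_0(N))$ be a newform congruent to $f$, with $k>6$ and $k\equiv2\pmod{p-1}$. It is ordinary at $p$. For $r,s\in\mathbb{P}^1(\Q)$ and $P\in\Z[z]$ of degree at most $k-2$, write
$$2\pi i\int_r^s g(z)P(z)\,dz=\Omega_g^+\,\phi^+\{r,s\}(P)+\Omega_g^-\,\phi^-\{r,s\}(P).$$
Here $\phi^\pm$ are eigenvectors for $z\mapsto-z$, scaled to be integral with non-zero reduction. For $f$, the same recipe gives $\Omega_E^\pm$ up to units \cite[\S3]{GV}. For a Dirichlet character $\nu$ and $1\leq j\leq k-1$, put
$$\Lambda(g,\nu,j)=\frac{(j-1)!\,L(g,\nu,j)}{(2\pi i)^{j-1}\Omega_g^\pm},\qquad \pm=(-1)^{j-1}\nu(-1).$$
Let $Q$ be prime to $p$. Expanding $\nu$ in additive characters modulo $Q$ shows that these numbers, with the Euler factors at $Q$ removed, are the values of one element of $\Zb[(\Z/Q)^\times]$.

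In this section $\Sigma$ is a finite set of \emph{rational} primes, not containing $p$ and containing the divisors of $6N\mathrm{disc}(L)$. Define $\theta_g,\zeta\in R[1/p]^\times$ by
$$\theta_g=\left(\frac{(k-2)!}{(2\pi i)^{k-2}}\right)^2\frac{L^\Sigma(g/K,\bchi,k-1)}{\Omega_g^+\Omega_g^-},\qquad
\zeta=\frac{(k-3)!}{(2\pi i)^{k-2}}L^\Sigma(\bchi_\Q,k-2).$$
They are invertible because the Euler products converge. By Theorem \ref{thm:tate} below, $\zeta\in R$.

\subsection{The Eisenstein series}
Let $U=\mathrm{U}(2,2)$ be the quasi-split unitary group of $K/\Q$, acting on row vectors in the standard basis $e_1,e_2,f_1,f_2$. Let $Y$ be the $\Q$-space of Hermitian $2\times2$ matrices, with
$$(X,X')=\det(X+X')-\det X-\det X',\qquad X[x]=xX\,{}^t\bar x .$$
The Siegel parabolic consists of the elements $m(A)n(X)$ with $A\in\GL_2(K)$ and $X\in Y$.

A form of weight $k$ is a function $F(Z,u)$, holomorphic in $Z$ in the Hermitian half-space and smooth in $u\in U(\A_f)$, with $F(\gamma Z,\gamma u)=j(\gamma,Z)^kF(Z,u)$ for $\gamma\in U(\Q)$. Here $j=\det(CZ+D)$. All our forms are right invariant under $U(\Z_p)$. Let $\be$ be the standard character of $\A/\Q$, and write $F(Z,u)=\sum_S a_F(S,u)\be((S,Z))$. We call $F$ integral if all $a_F(S,u)$ with $u\in U(\A_f^p)$ are integral.

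Let $H=\mathrm{GU}(1,1)=(\GL_2\times K^\times)/\Q^\times$. Choose a smooth character $\kappa$ of $\A_{K,f}^\times$, unramified outside $\Sigma$ and trivial on $\widehat\Z^\times$, with $\kappa(t)=t^k$ for $t\in K^\times$. Then $g$ extends to a function $\bg(\tau,h)$, $h\in H(\A_f)$, on which $\A_{K,f}^\times$ acts by $\kappa$, such that
$$\bg(\tau,1)=g(\tau),\qquad\bg(\gamma\tau,\gamma h)=j(\gamma,\tau)^k\bg(\tau,h)\quad(\gamma\in H(\Q)^+).$$
Its right translates span a representation $\bigotimes_r\mathcal V_r$, and $\bg=\otimes\bg_r$. By the $q$-expansion principle, the translates under $H(\A_f^p)$ have integral $q$-expansions.

Let $P\subset U$ be the stabilizer of $Kf_2$. An element $b\in P$ multiplies $f_2$ by a scalar $t(b)$, and acts on $f_2\wedge f_2^\perp$ through an element $b^\flat\in H$ of similitude $\Nm t(b)$. We have $(bZ)_{11}=b^\flat Z_{11}$ and $j(b,Z)=j(b^\flat,Z_{11})$. Consider smooth sections $\Phi=\Phi_\Sigma\otimes\bigotimes_{r\notin\Sigma}\Phi_r$ on $U(\A_f)$ satisfying
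$$\Phi(bu)=\bchi(t(b))^{-1}\,b^\flat\cdot\Phi(u).$$
For $r\notin\Sigma$ we take $\Phi_r$ spherical with $\Phi_r(1)=\bg_r$. We require $\Phi_\Sigma$ to take values in the $R$-span of $H(\Q_\Sigma)\bg_\Sigma$. The Klingen Eisenstein series
$$\mathcal E(Z,u)=\sum_{\gamma\in P(\Q)\backslash U(\Q)}j(\gamma,Z)^{-k}\,\Phi(\gamma u)\big((\gamma Z)_{11},1\big)$$
converges absolutely because $k>6$. It is a form of weight $k$ with coefficients in $R[1/p]$. The Siegel operator sends $\mathcal E(\cdot,u)$ to $\Phi(u)(\cdot,1)$. Hence
\begin{equation}\label{eq:constant}
a_{\mathcal E}(S,u)\in R\qquad\text{if }\det S=0\text{ and }u\in U(\A_f^p).
\end{equation}

\subsection{Unfolding}
Let $\ell\in\Sigma$ and $S=\diag(1,\ell)$. Let $\varphi$ be a locally constant $R$-valued function on $\{x\in K_\Sigma^2:S[x]\in\Q_\Sigma^\times\}$, compactly supported modulo $K_\Sigma^\times$, with $\varphi(tx)=\bchi(t)^{-1}\varphi(x)$ for $t\in K_\Sigma^\times$. For $n$ prime to $\Sigma$, put
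$$r_\varphi(n)=\sum_{(\fa,x)}\bchi(\fa)\varphi(x).$$
The sum is over the $K^\times$-orbits of pairs in which $\fa$ is a fractional ideal of $\cO_K[1/\Sigma]$, $0\neq x\in(\fa^{-1})^{\oplus2}$, and the prime-to-$\Sigma$ part of $S[x]\Nm\fa$ is $n$.

The following is a Hermitian analogue of a formula of B\"ocherer \cite{Bo}. We derive it directly, since we need it exactly and at level prime to $p$.

\begin{prop}\label{prop:unfold}
For each such $\varphi$ there is a section $\Phi_\Sigma$ with
$$a_{\mathcal E}(S,1)=\frac{(2\pi i)^{k-1}}{(k-2)!\,L^\Sigma(g/K,\bchi,k-1)}\sum_n a(n)r_\varphi(n)n^{1-k}.$$
\end{prop}
\begin{proof}
The Siegel parabolic has two orbits on $P\backslash U$, and the closed one contributes only singular coefficients. Let $\gamma_0$ be the Weyl element in the plane $\langle e_2,f_2\rangle$. For $0\neq x\in K^2$, put $\gamma_x=\gamma_0m(A)$, where $A\in\SL_2(K)$ has bottom row $x$. Then
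$$j(\gamma_x,Z)=Z[x],\qquad(\gamma_xZ)_{11}=\det Z/Z[x].$$
Define $w_x\in Y$ by $(Z,w_x)=Z[x]$. The open orbit is represented by the $\gamma_xn(X)$ with $x\in\mathbb{P}^1(K)$ and $X\in Y/\Q w_x$. Let $c_y(v)$ denote the coefficient of $\be(y\tau)$ in $v(\tau,1)$. Unfolding gives
$$a_{\mathcal E}(S,1)=\sum_{x\in\mathbb{P}^1(K)}J_\infty(x)\int_{Y(\A_f)/\A_fw_x}c_y\big(\Phi(\gamma_xn(X))\big)\,\be(-(S,X))\,dX,\qquad y=S[x].$$
To compute $J_\infty(x)$, move $x$ to $(0,1)$ by $\SL_2(\mathbb{C})$. The Gaussian integral in the off-diagonal entry gives a factor $Z_{22}/(2iy)$, and what remains is the Fourier transform of $Z_{22}^{1-k}$ at $\det S/y$. So, up to a unit independent of $x$,
$$J_\infty(x)=\frac{(2\pi i)^{k-1}}{(k-2)!}\,y^{1-k}.$$

The functional $c_y$ is a product of local Whittaker functionals. We normalize the factor at $r\notin\Sigma$ by
$$c_y(\diag(d',d)^{-1}\bg_r)=d^{-k}a_r(yd/d')\qquad(d,d'\in r^\Z),$$
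where $a_r(y)=a(r^{\ord_ry})$ for $y\in\Z_r$ and $a_r(y)=0$ otherwise. The integral becomes $J_\Sigma(x)\prod_{r\notin\Sigma}J_r(x)$. A change of variables shows that every factor satisfies
\begin{equation}\label{eq:homog}
J(tx)=\bchi(t)^{-1}|\Nm t|^{1-k}J(x).
\end{equation}

\emph{The primes $r\notin\Sigma$.} Suppose first that $x$ is primitive at $r$. After a change of basis,
$$x=(0,1),\qquad S=\begin{pmatrix}m&b\\ \bar b&y\end{pmatrix},\quad\det S\in\Z_r^\times,\qquad X=\begin{pmatrix}s&z\\ \bar z&t\end{pmatrix}.$$
The integrand does not depend on $s$. Let $d$ be the denominator of $t$, and $\fe\subset\cO_K\otimes\Z_r$ the denominator ideal of $dz$. The vector $f_2\gamma_0n(X)=(0,1,\bar z,t)$ has content $(d\fe)^{-1}$.

Take $s=0$ if $d=1$, and $s=\Nm z/t$ otherwise. The polynomials $d\,\Nm\fe\cdot\det(Z+X)$ and $d\,(Z+X)[x]$ then have integral coefficients. Write $\gamma_0n(X)\in b_0U(\Z_r)$ with $b_0\in P(\Q_r)$. It follows that $\diag(d\,\Nm\fe,d)\,b_0^\flat$ is integral. Its similitude is a unit, so it lies in $H(\Z_r)$. Therefore
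$$J_r(x)=\sum_{d}\sum_{\Nm\fe\mid y}\bchi(d\fe)\,d^{-k}a_r(y/\Nm\fe)\,I(d,\fe),$$
where $I(d,\fe)$ is the integral of $\be(-ys-mt+\mathrm{Tr}(b\bar z))$ over the $(z,t)$ with these denominators. There are three cases.
\begin{itemize}
\item If $d=1$, then $I$ is a Ramanujan sum. Since $b$ is a unit when $r\mid y$, it equals $\mu(\fe)$.
\item If $d>1$ and $r\nmid y$, then $\fe=1$ and
$$ys+mt-\mathrm{Tr}(b\bar z)=\tfrac yt\,\Nm(z-bt/y)+t\det S/y .$$
The $z$-integral is $\epsilon(d)d$, and the $t$-integral is $\mu(d)$.
\item If $d>1$ and $r\mid y$, replace $z$ by $z+z'/r$ with $z'$ integral. The integrand is multiplied by $\be(\mathrm{Tr}((b-yz/t)\bar z')/r)$. This character is non-trivial, as $b$ is a unit and $yz/t$ is an integral non-unit. So $I=0$.
\end{itemize}
Let $\alpha,\beta$ be the roots of $X^2-a(r)X+r^{k-1}$, and put $\tilde a(r^i)=(\alpha^{i+1}-\beta^{i+1})/(\alpha-\beta)$ for all $i\in\Z$. Then $\tilde a(r^{-1})=0$ and $\tilde a(r^{-2})=-r^{1-k}$. The three cases combine to
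$$J_r(x)=\sum_\fe\mu(\fe)\bchi(\fe)\,\tilde a(r^{\ord_ry}/\Nm\fe).$$
On the sequence $\alpha^i$, this operation is multiplication by $\prod_{\lambda\mid r}(1-\bchi(\lambda)(\beta r^{1-k})^{\deg\lambda})$, since $\alpha^{-1}=\beta r^{1-k}$. The same holds with $\alpha$ and $\beta$ exchanged. Together with \eqref{eq:homog}, this gives, for arbitrary $x$,
$$L_r(g/K,\bchi,k-1)\,J_r(x)=\sum_{\fa\,:\ \fa x\text{ integral}}\bchi(\fa)\,a_r(y\Nm\fa)\,\Nm\fa^{1-k},$$
where $\fa$ runs over the fractional ideals at $r$.

\emph{The primes in $\Sigma$.} By \eqref{eq:homog}, $|y|_\Sigma^{k-1}J_\Sigma(x)$ has the same homogeneity as $\varphi$. It remains to make it equal to a given unit multiple of $\varphi$. Choose $x\mapsto A(x)\in\SL_2(K_\Sigma)$ continuously on the support of $\varphi$ in $\mathbb{P}^1(K_\Sigma)$. The map $(b,x,X)\mapsto b\gamma_0n(X)m(A(x))$, with $X_{11}=0$, is an open embedding into $U(\Q_\Sigma)$.

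Let $\Phi_\Sigma$ be supported where $X$ lies in a small ball, with value $\varphi'(x)\diag(y,1)^{-1}\bg_\Sigma$ at $b=1$. Then $J_\Sigma(x)$ is $\varphi'(x)$ times a locally constant unit, because the volume of the ball is a unit. A suitable $\varphi'$ gives the result.
\end{proof}

\subsection{A unit numerator}
Let $Q$ be prime to $p$, and let $K_Q$ be the ray class field of $K$ modulo $Q$. For a point $x$ of order $Q$ on an elliptic curve $A$, let $\vartheta(A,x)$ be the value of the Siegel unit. It is well defined after tensoring with $\Z[1/6Q]$ \cite[\S1]{Ka}. The distribution relation gives, for a prime $r\nmid Q$,
\begin{equation}\label{eq:dist}
\prod_{C\subset A,\ \#C=r}\vartheta(A/C,x)=\vartheta(A,x)^r\,\vartheta(A,rx).
\end{equation}
Fix $A_0$ with complex multiplication by $\cO_K$, and an $\cO_K$-isomorphism $\iota_0:\cO_K/Q\simeq A_0[Q]$. For $\fa$ prime to $Q$, let $(A_\fa,\iota_\fa)$ be the quotient by $A_0[\fa]$. The elements $\vartheta_\fa=\vartheta(A_\fa,\iota_\fa(1))$ are the conjugates over $K$ of an elliptic unit of $K_Q$.

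The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:aux}
Let $Q_0$ be prime to $p$ and divisible by the primes of $\Sigma$ and the conductor of $L/K$. There are a multiple $Q$ of $Q_0$ prime to $p$, an even character $\eta_0$ of $(\Z/Q)^\times$, and a quotient $a\mapsto[a]$ of $(\Z/Q)^\times$ onto a $p$-group $\Delta$, with the following properties.
\begin{enumerate}
\item With the Euler factors at $Q$ removed, $\Lambda(g,\chi_{0,\Q}\eta_0,k-2)\Lambda(g,\eta_0^{-1},k-1)$ is a unit.
\item The sum over the ray classes modulo $Q$
$$e=\sum_\fa\vartheta_\fa\otimes\chi_0(\fa)\eta_0(\Nm\fa)[\Nm\fa]\in K_Q^\times\otimes\overline\F_p[\Delta]$$
satisfies $e+c(e)\neq0$.
\end{enumerate}
\end{lem}

\begin{prop}\label{prop:unit}
After enlarging $\Sigma$, there are $\Phi_\Sigma$ and $S$ such that $\zeta\,\theta_g\,a_{\mathcal E}(S,1)\in R^\times$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:aux} with $8\,\mathrm{disc}(K)\mid Q_0$, and put $\eta(a)=\eta_0(a)[a]$. Let $m$ be a large integer.

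\emph{The prime $\ell$.} Let $K'=K_Q(\mu_{p^m})$. Choose $\sigma_0\in G_\Q$ acting as $c$ on $K_Q$ and trivially on $\mu_{p^m}$. Let $\kappa_e$ be the Kummer character of $e$ on $G_{K'}$. For $\gamma\in G_{K'}$ we have
$$\kappa_e((\sigma_0\gamma)^2)=\kappa_e(\sigma_0^2)+\kappa_{e+c(e)}(\gamma).$$
Since $p$ is unramified in $K_Q$, the map $K_Q^\times/p\to K'^\times/p$ is injective. So the right side is non-zero for some $\gamma$. As $\SL_2(\F_p)$ is perfect, we can also require $\mathrm{tr}\,\overline\rho(\sigma_0\gamma)\neq2$.

Chebotarev's theorem now gives a prime $\ell$ with
$$\ell\equiv-1\ (\mathrm{mod}\ Q),\qquad \ell\equiv1\ (\mathrm{mod}\ p^m),\qquad a_\ell(E)\not\equiv2\ (\mathrm{mod}\ p),$$
and a place above $\ell$ at which $e$ has non-zero reduction in $\F_{\ell^2}^\times\otimes\overline\F_p[\Delta]$. Replace $\Sigma$ by the set of primes dividing $Q\ell$. The element
$$\Lambda_\eta=\Lambda^\Sigma(g,\bchi_\Q\eta,k-2)\,\Lambda^\Sigma(g,\eta^{-1},k-1)$$
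is a unit of the local ring $R[\Delta]$, since the Euler factors at $\ell$ are units.

\emph{A function on supersingular points.} The prime $\ell$ is inert in $K$. As $-\ell\equiv1\pmod Q$, the quaternion algebra $B=K\oplus Kj$ with $j^2=-\ell$ is ramified exactly at $\ell$ and $\infty$. Identify $x\in K^2$ with $x_1+x_2j$, so that $S[x]$ is the reduced norm.

The reduction of $A_0$ is supersingular, and its endomorphism ring is a maximal order $\cO_B\supset\cO_K$ of $B$. For $r\notin\Sigma$, the local maximal orders containing $\cO_K$ are conjugate under $(K\otimes\Q_r)^\times$. Replacing $A_0$ by some $A_\fa$ multiplies $e$ by a unit, so we may assume $\cO_B=\cO_K\oplus\cO_Kj$ away from $\Sigma$.

Let $\mathcal U\subset\widehat\cO_B^\times$ be the principal congruence subgroup of level $Q$. By Deuring's correspondence, $B^\times\backslash\widehat B^\times/\mathcal U$ is the set of pairs $(A,\iota)$, where $A/\overline\F_\ell$ is supersingular and $\iota:\cO_K/Q\simeq A[Q]$ is a group isomorphism. All these pairs are defined over $\F_{\ell^2}$. An idele generating $\fa^{-1}$ corresponds to the reduction of $(A_\fa,\iota_\fa)$.

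Fix a surjection $\lg:\F_{\ell^2}^\times\to\Z/p^m$. Let $\det\iota\in(\Z/Q)^\times$ be defined by the Weil pairing, with $\det\iota_0=1$. Let $h$ be a $\Zb[\Delta]$-valued function such that
$$h(A,\iota)\equiv\eta(\det\iota)\,\lg\vartheta(A,\iota(1))\pmod{p^m}.$$
For a function $h'$ on the double cosets, put
$$\mathcal P(h')=\sum_{t\in K^\times\backslash\widehat K^\times/(\mathcal U\cap\widehat K^\times)}\bchi(t)^{-1}h'(t),\qquad (T_nh')(b)=\sum_\beta h'(b\beta).$$
Here $n$ is prime to $\Sigma$, and $\beta$ runs over the elements of $\prod_{r\notin\Sigma}\cO_{B,r}$ whose norm generates $(n)$, modulo units.

For a prime $r\notin\Sigma$, let $Z_r$ be translation by $r\in\Q_r^\times$; it sends $\iota$ to $r^{-1}\iota$. Then $Z_r^{-1}T_r$ is the sum over the quotients $A/C$. Thus \eqref{eq:dist} gives $T_rh\equiv r\eta(r)Z_rh+\eta(r)^{-1}h$. Since $\mathcal P\circ Z_r=\bchi_\Q(r)\mathcal P$, we obtain
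\begin{equation}\label{eq:cong}
\mathcal P(T_nh)\equiv\sigma(n)\mathcal P(h)\pmod{p^m},\qquad\sigma(n)=\sum_{ab=n}a\,\bchi_\Q\eta(a)\,\eta(b)^{-1}.
\end{equation}
The image of $\mathcal P(h)$ in $\overline\F_p[\Delta]$ is $\lg e\neq0$.

\emph{The function $\varphi$.} By strong approximation, the double cosets have representatives $b_i\in B_\Sigma^\times$. Their stabilizers in $B^\times$ are trivial because $Q\geq3$. Let $\varphi_i$ be supported on $K_\Sigma^\times\mathcal U_\Sigma b_i^{-1}$, with value $\bchi(t)^{-1}$ on $t\,\mathcal U_\Sigma b_i^{-1}$. Put $\varphi=\sum_ih(b_i)\varphi_i$.

Each $t\beta$ occurring in $\mathcal P(T_nh)$ lies in $xb_i\mathcal U$ for a unique $i$ and a unique $x\in B^\times$. Let $\fa$ be the ideal generated by $t^{-1}$ away from $\Sigma$. Counting by the pairs $(\fa,x)$ gives $r_\varphi(n)=\mathcal P(T_nh)$.

\emph{The Rankin--Selberg value.} The series $\sum r_\varphi(n)q^n$ and $\sum\sigma(n)q^n$, over $n$ prime to $\Sigma$, are integral modular forms of weight $2$ and character $\bchi_\Q$. They have a common level $N'$ whose prime divisors are those of $\Sigma$. For any such form $F=\sum b(n)q^n$, the Rankin--Selberg formula \cite[(2.4)]{Sh} reads
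$$\zeta\sum_n a(n)b(n)n^{1-k}=C_k\,\big\langle\mathrm{Tr}^{N'}_N(FG_{k-2}),g\big\rangle .$$
Here $C_k$ depends only on $k$, and $G_{k-2}$ is an Eisenstein series with constant term $\zeta$ and integral coefficients. The trace preserves integrality because $p\nmid N'$. So the left side has denominators bounded independently of $F$, $m$ and $\ell$.

Apply this bound to the difference in \eqref{eq:cong}, divided by $p^m$, and use
$$L^\Sigma(\bchi_\Q,k-2)\sum_n a(n)\sigma(n)n^{1-k}=L^\Sigma(g,\bchi_\Q\eta,k-2)\,L^\Sigma(g,\eta^{-1},k-1).$$
For $m$ large, Proposition \ref{prop:unfold}, extended linearly to $R[\Delta]$, gives
$$\zeta\,\theta_g\,a_{\mathcal E}(S,1)\in\Lambda_\eta\,\mathcal P(h)+pR[\Delta].$$
This element is non-zero in $\overline\F_p[\Delta]$. So its coefficient at some element of $\Delta$ is a unit of $R$, and we take the corresponding coefficient of $\varphi$.
\end{proof}

\section{The Eisenstein divisibility}\label{sec:eis}
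Here we turn the denominator found above into Selmer classes, and then pass to weight two.

\subsection{Selmer complexes}\label{ss:complex}
Let $\rho_g$ be the lattice in the Galois representation of $g$ with $\mathrm{tr}\,\rho_g(\Fr_r)=a(r)$, and put $T_g=\rho_g(2-k)$. We also allow $g=f$, so that $T_f=T$. At $p$ there is an exact sequence $0\to T_g^+\to T_g\to T_g^-\to0$. Modulo the maximal ideal, $T_g^-$ is unramified with Frobenius eigenvalue $a_p(E)$, and $T_g^+$ is ramified. Assumption \ref{assu}.(1) gives
\begin{equation}\label{eq:na}
a_p(E)\not\equiv\chi_0(v)^{\pm1}\qquad(v\mid p).
\end{equation}
Let $\Sigma$ be a set of primes of $K$ as in the introduction. Consider the perfect complex of $R$-modules
$$\mathrm{Cone}\Big(\mathrm R\Gamma(\cO_K[1/p\Sigma],T_g\otimes\bchi)\to\bigoplus_{v\mid p}\mathrm R\Gamma(K_v,T_g^-\otimes\bchi)\Big)[-1].$$
Over the residue field, the global $\rH^0$ and the local $\rH^0$ and $\rH^2$ vanish, and the Euler characteristic is zero. So the complex is represented by a square matrix in degrees $1$ and $2$. Let $\cL_g=\cL_g^\Sigma\in R$ be its determinant, which is defined up to a unit and commutes with base change.

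After tensoring with $\Q_p/\Z_p$, the $\rH^1$ of the complex is
$$\Sel^\Sigma(T_g\otimes\bchi)=\ker\Big(\rH^1(\cO_K[1/p\Sigma],T_g\otimes\bchi\otimes\Q_p/\Z_p)\to\bigoplus_{v\mid p}\rH^1(K_v,T^-_g\otimes\bchi\otimes\Q_p/\Z_p)\Big).$$
Hence $\cL_g$ generates the Fitting ideal of the dual of this group. Adding a prime $v$ to $\Sigma$ multiplies both $\cL_g$ and $\theta_g$ (or $\theta$, if $g=f$) by
$$P_v=\det(1-\Nm v^{-1}\Fr_v\mid T_g\otimes\bchi).$$
This is not a zero divisor, by the Weil bounds.

For $g=f$, the local condition at $p$ is the Kummer condition, by \eqref{eq:na} and \cite[\S2]{Gr}. By Shapiro's lemma, Theorem \ref{thm:main} is therefore the assertion that $\cL_fR=\theta R$ for every local factor $R$.

We need the analogous statement for characters. It is the equivariant Tamagawa number conjecture for $\Q(k-2)$ over a real abelian field \cite{BF}, combined with the computation of the local term at an unramified prime $p$ \cite{BN}, \cite{BF}, and rewritten by Poitou--Tate duality.

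\begin{thm}[Burns--Flach]\label{thm:tate}
Let $k$ and $\Sigma$ be as in \S\ref{ss:g}, and put $W=\bchi_\Q(3-k)\otimes\Q_p/\Z_p$. Then $\zeta$ generates the Fitting ideal over $R$ of the dual of
$$\ker\big(\rH^1(\Z[1/p\Sigma],W)\to\rH^1(\Q_p,W)\big).$$
\end{thm}

\subsection{Congruences with cusp forms}
Let $g$ be as in \S\ref{ss:g}, and take $\Sigma$, $\mathcal E$ and $S$ from Proposition \ref{prop:unit}. Fix a neat level of $\mathcal E$ which is maximal outside $\Sigma$.

For a split prime $r=\lambda\bar\lambda\notin\Sigma$, identify $U(\Q_r)$ with $\GL_4(K_{\bar\lambda})$. Let $t_\lambda$ be $\kappa(\lambda)^{-1}$ times the Hecke operator of $\diag(1,1,1,r^{-1})$. For $b=\diag(a,h,d)$ in the Levi subgroup $\GL_1\times\GL_2\times\GL_1$, the two components of $b^\flat$ are $dh$ and $dh/\det b$. Reading off the Satake parameters of the induced representation, we find that $t_\lambda$ acts on $\mathcal E$ by the trace of $\Fr_\lambda$ on
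$$r_{\mathcal E}=\bchi^{-1}\oplus T_g\oplus\bchi^c(3-k).$$

At $p$, identify $U(\Q_p)$ with $\GL_4(\Q_p)$ through $K\subset\overline\Q_p$. Let $t_i$ be the Hecke operator of the diagonal matrix with $i$ entries $p$ and $4-i$ entries $1$, and put
$$u_1=p^{-2}t_1,\qquad u_2=p^{-4}t_2,\qquad u_3=p^{-k-2}t_3.$$
These operators preserve integrality. Indeed, take coset representatives in the Siegel parabolic. Those with given diagonal blocks, of determinants $p^a$ and $p^b$ where $a+b=i$, form one unipotent orbit of size $p^{a(2-b)}$. Their sum acts on Fourier expansions as $p^{kb+a(2-b)}$ times an integral operator.

Let $\mathcal H$ be the polynomial ring over $R$ on the $u_i$ and the $t_\lambda$ with $\lambda\nmid p$. Let $J\subset R$ be the ideal of eigenvalues on $\mathcal E$ of those elements of $\mathcal H$ which kill all cusp forms of our weight and level.

\begin{lem}\label{lem:J}
$J\subset\zeta\theta_gR$.
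\end{lem}
\begin{proof}
Consider a toroidal compactification, with boundary $D$, of the smooth integral model of the Shimura variety. It has dimension $4\leq p$, and its log canonical bundle is the bundle $\omega^4$ of forms of weight $4$. As $k>4$ is even, $\rH^1(\omega^k(-D))=0$ by Lan--Suh \cite[Theorem 4.1]{LS}. So cusp forms with torsion coefficients lift to characteristic zero.

By \eqref{eq:constant} and the $q$-expansion principle, $\mathcal E$ defines a cusp form with coefficients in $R[1/p]/R$. Hence $\mathcal E$ is the sum of a cusp form and an integral form. It follows that $J\mathcal E$ is integral. Now apply Proposition \ref{prop:unit}.
\end{proof}

Suppose that $J\neq R$. Let $\TT$ be the local factor of the cuspidal quotient of $\mathcal H$ which maps onto $R/J$, and let $I$ be the kernel of $\TT\to R/J$. The ring $\TT$ is reduced.

Each eigensystem $\pi$ of $\TT$ is cohomological. By \cite[Theorem 2.3.3]{ACC}, after a twist depending only on $\kappa$, it has a semisimple representation $r_\pi:G_K\to\GL_4(\overline\Q_p)$ with the following properties.
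\begin{itemize}
\item It is unramified outside $p\Sigma$, $\mathrm{tr}\,r_\pi(\Fr_\lambda)=t_\lambda(\pi)$, and $r_\pi^c\simeq r_\pi^\vee(3-k)$.
\item At $v\mid p$ it is crystalline with Hodge--Tate weights $1,0,3-k,2-k$, the cyclotomic character having weight $1$. Its Frobenius eigenvalues are given by the Satake parameters, by the same rule as for $r_{\mathcal E}$.
\end{itemize}
By Chebotarev's theorem the traces lie in $\TT$, and they are congruent modulo $I$ to those of $r_{\mathcal E}$.

\begin{lem}\label{lem:galois} $ $
\begin{enumerate}
\item At $v\mid p$, $r_\pi$ has a two-dimensional subrepresentation with the residual constituents of $T_g^+\oplus\chi_0^{-1}$. The quotient has those of $\chi_0^c(3-k)\oplus T_g^-$. These four characters are distinct.
\item No constituent of $r_\pi$ is a character.
\item On a constituent which is stable under $r\mapsto r^{c\vee}(3-k)$, the resulting pairing is symmetric.
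\end{enumerate}
\end{lem}
\begin{proof}
(1) Put $(h_1,\dots,h_4)=(0,1,k-2,k-1)$. Let $y_1,\dots,y_4$ be $p^{-1/2}$ times the Satake parameters at $p$, ordered by valuation. The eigenvalue of $u_i$ is $p^{-h_1-\dots-h_i}$ times their $i$-th elementary symmetric function. The central element $p$ acts with valuation $2k$, so $\ord_p\prod y_i=\sum h_i$.

For $\mathcal E$ this gives $\ord_py_i=h_i$, because $g$ is ordinary. So the $u_i$ are units of $\TT$. Hence $\ord_py_i=h_i$ for $\pi$ as well, and the residues of $y_i/p^{h_i}$ agree for $\pi$ and $\mathcal E$. By weak admissibility $r_\pi$ is ordinary, with the same ordered residual graded pieces as $r_{\mathcal E}$. They are distinct by \eqref{eq:na}.

(2) By duality we may suppose that the character lifts $\chi_0^{-1}$. By (1) it has Hodge--Tate weight $0$ at both places above $p$, so it has finite order. The absolute values of the eigenvalues of $r_\pi(\Fr_\lambda)$ have geometric mean $r^{(3-k)/2}$. The Satake parameters of a unitary representation of $\GL_4(\Q_r)$ are bounded by $r^{3/2}$, so $k\leq6$. This is a contradiction.

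(3) By the proof of \cite[Theorem 2.3.3]{ACC}, $r_\pi$ is a sum of twists of representations attached to discrete conjugate self-dual automorphic representations. By (2) these have rank $2$ or $4$. A non-cuspidal one would give $r'\oplus r'(1)$, which the residual constituents exclude. So they are cuspidal, and \cite[Theorem 1.2]{BC2} applies.
\end{proof}

\subsection{The lattice construction}
\begin{prop}\label{prop:weightk}
For $g$ as in \S\ref{ss:g} and every $\Sigma$ as in the introduction, $\cL_g\in\theta_gR$.
\end{prop}
\begin{proof}
The factors $P_v$ can be cancelled, so we may take $\Sigma$ as above. By Lemma \ref{lem:J} it suffices to show $\cL_g\zeta\in J$, and we may assume $J\neq R$.

Number the three summands of $r_{\mathcal E}$ in the order written. They are residually absolutely irreducible and distinct. By \cite[Theorem 1.4.4 and Proposition 1.5.1]{BC1}, the image $\mathcal R$ of $\TT[G_K]$ in $\prod_\pi\mathrm{End}(r_\pi)$ is a generalized matrix algebra. It has idempotents $e_1,e_2,e_3$, and its entries lie in finite $\TT$-modules $A_{ij}\subset\TT[1/p]$. For $i\neq j$ we have $A_{ij}A_{ji}\subset I$. The diagonal blocks reduce modulo $I$ to the summands of $r_{\mathcal E}$. Put
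$$N_2=A_{21}/(IA_{21}+A_{23}A_{31}),\qquad N_3=A_{31}/(IA_{31}+A_{32}A_{21}).$$

We claim that
\begin{equation}\label{eq:fitt}
\Fitt_R(N_2)\,\Fitt_R(N_3)\subset J .
\end{equation}
Let $\mathbf x$ and $\mathbf y$ be columns of generators of $A_{21}$ and $A_{31}$. Let $M_2$ and $M_3$ be square matrices of relations over $R$ among their images in $N_2$ and $N_3$. Then
$$\begin{pmatrix}M_2'&B\\ C&M_3'\end{pmatrix}\begin{pmatrix}\mathbf x\\ \mathbf y\end{pmatrix}=0,$$
where $M_i'\equiv M_i\pmod I$, and $B$ and $C$ have entries in $A_{23}$ and $A_{32}$. By Lemma \ref{lem:galois}.(2), the column is non-zero in every field factor of $\TT[1/p]$. So the determinant vanishes. Each term in its expansion involves equally many entries of $B$ and of $C$. Hence $\det M_2\det M_3\in I\cap R=J$, which proves \eqref{eq:fitt}.

The lattice $\mathcal Re_1$ has quotients which are extensions of $\bchi^{-1}\otimes R/J$ by $T_g\otimes N_2$ and by $\bchi^c(3-k)\otimes N_3$. Pushing them out defines maps
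\begin{align*}
\mathrm{Hom}_R(N_2,R\otimes\Q_p/\Z_p)&\to\rH^1(\cO_K[1/p\Sigma],T_g\otimes\bchi\otimes\Q_p/\Z_p),\\
\mathrm{Hom}_R(N_3,R\otimes\Q_p/\Z_p)&\to\rH^1(\cO_K[1/p\Sigma],\bchi\bchi^c(3-k)\otimes\Q_p/\Z_p).
\end{align*}
They are injective, since $e_i\mathcal Re_1$ acts as zero on a split extension (cf.\ \cite[Theorem 1.5.5]{BC1}).

At $v\mid p$, every subquotient of $\mathcal Re_1$ inherits the filtration of Lemma \ref{lem:galois}.(1). In that filtration $\chi_0^{-1}$ occurs only in the submodule, while $T_g^-$ and $\chi_0^c(3-k)$ occur only in the quotient. So the induced extensions by $T_g^-\otimes N_2$ and by $\bchi^c(3-k)\otimes N_3$ split at $v$. In particular $N_2$ is a quotient of the dual of $\Sel^\Sigma(T_g\otimes\bchi)$, and $\cL_g\in\Fitt_R(N_2)$.

It remains to descend the second map to $\Q$. Let $\varepsilon_p$ be the cyclotomic character. The anti-involution $\sigma^*=\varepsilon_p(\sigma)^{3-k}c\sigma^{-1}c$ acts on $\mathcal R$, and we may choose the idempotents with $e_1^*=e_3$ \cite[Lemma 1.8.2]{BC1}.

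Suppose that $x\in e_3\mathcal Re_1$ is non-zero on $r_\pi$. Then the lines $e_1r_\pi$ and $e_3r_\pi$ lie in one constituent. On it, $*$ is the adjunction for a symmetric form, by Lemma \ref{lem:galois}.(3). For $w\in e_1r_\pi$ we get $\langle xw,w\rangle=\langle x^*w,w\rangle$, and the two lines pair non-trivially. Thus $*$ is the identity on $e_3\mathcal Re_1$.

For the cocycle $z(\sigma)=\bchi(\sigma)e_3\sigma e_1\in N_3$, this says $z(c\sigma c)=-z(\sigma)$. The character $\bchi_\Q(3-k)$ is the odd extension of $\bchi\bchi^c(3-k)$ to $G_\Q$. So the second map lands in the Selmer group of Theorem \ref{thm:tate}, and $\zeta\in\Fitt_R(N_3)$. Now \eqref{eq:fitt} gives $\cL_g\zeta\in J$.
\end{proof}

\subsection{Passing to weight two}
The Hida family through $f$ is \'etale over weight space at $f$. Choose weights $k>6$, $k\equiv2\pmod{p-1}$, tending $p$-adically to $2$. The family gives newforms $g_k$ as in \S\ref{ss:g}, whose Galois representations and unit roots $\alpha_k$ converge to those of $g_2=f$. Put
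$$\mathfrak E_k(\chi)=\prod_{v\mid p}\big(1-\chi(v)\alpha_k^{-1}\big)\big(1-\chi(v)^{-1}\alpha_k^{-1}p^{k-2}\big).$$
We use the following consequence of the existence of Hida's $p$-adic Rankin--Selberg $L$-function (\cite{Hi}; see also \cite[Theorem 2.7.4]{KLZ}).

\begin{thm}[Hida]\label{thm:hida}
There are non-zero constants $C_k'$ such that, for every finite order character $\chi$ of $G_K$ unramified at $p$,
$$C'_k\,\mathfrak E_k(\chi)\,\chi(\theta_{g_k})\longrightarrow\mathfrak E_2(\chi)\,\chi(\theta).$$
Here both sides are formed with any $\Sigma$ containing the primes which divide $N$ or ramify for $\chi$.
\end{thm}

\begin{thm}\label{thm:div}
$\cL_f\in\theta R$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:nonvanishing} there is a Dirichlet character $\eta$ of large $3$-power order such that $\mathfrak E_2(\chi)\chi(\theta)$ is a unit for $\chi=\eta\circ\Nm$. For this $\chi$, the number
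$$\chi(\theta_{g_k})=\Lambda^\Sigma(g_k,\eta,k-1)\,\Lambda^\Sigma(g_k,\eta\epsilon,k-1)$$
is integral. So $\ord_pC'_k\leq0$ for $k$ close to $2$.

By \eqref{eq:na}, $\mathfrak E_k(\bchi)$ and $\mathfrak E_2(\bchi)$ are units of $R$. Proposition \ref{prop:weightk} therefore gives $\cL_{g_k}\in C'_k\mathfrak E_k(\bchi)\theta_{g_k}R$. Given $m$, for $k$ close to $2$ we have $T_{g_k}/p^m\simeq T/p^m$, compatibly with the filtrations at $p$. So $\cL_{g_k}$ and $\cL_f$ generate the same ideal modulo $p^m$. By Theorem \ref{thm:hida}, $\cL_f\in\theta R+p^mR$ for every $m$.
\end{proof}

\section{The main conjecture}\label{sec:main}
We now show that Theorem \ref{thm:div}, applied to a larger field, forces equality. For a finite module $M$ over a $p$-adic ring of integers with uniformizer $\varpi$, put $\mathrm{s}(M)=\mathrm{length}(M)\cdot\ord_p(\varpi)$.

\subsection{Twisting at Kolyvagin primes}
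The next lemma follows the method of Mazur--Rubin \cite[\S\S3.6, 4.1]{MR}, and does not depend on the previous sections. We need it in two situations, in both of which the coefficient ring is unramified over $\Z_p$.
\begin{enumerate}
\item[(a)] $F=K$ and $T_0=T\otimes\chi_0$, with the local condition of \S\ref{ss:complex} at $p$.
\item[(b)] $F=\Q$ and $T_0=\mathrm{Ind}_K^\Q\xi^{-1}$, with the zero local condition at $p$. Here $\xi\neq\xi^c$ has order prime to $p$, $T_0$ is unramified outside $\Sigma$, and $\xi$ is non-trivial on every decomposition group above $p\Sigma$.
\end{enumerate}
Let $\overline T$ be the reduction of $T_0$, which is absolutely irreducible. Let $\psi$ be a character of $G_F$ of $p$-power order which is locally trivial above $p\Sigma$. Put $W_\psi=T_0\otimes\psi\otimes\Q_p/\Z_p$. Let $\Sel(\psi)\subset\rH^1(F,W_\psi)$ consist of the classes which satisfy the given condition at $p$, are trivial at $\Sigma$ and where $\psi$ ramifies, and are unramified elsewhere.

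\begin{lem}\label{lem:kill}
Let $s=\dim\Sel(1)[p]$ and $m\geq1$. There are primes $\fq_1,\dots,\fq_s$ of $F$ outside $p\Sigma$, and characters $\psi_i$ of order $p^m$, such that:
\begin{enumerate}
\item $\psi_i$ is totally ramified at $\fq_i$, unramified elsewhere, and locally trivial above $p\Sigma$;
\item $\Nm\fq_i\equiv1\pmod{p^m}$ and $\dim\overline T/(\Fr_{\fq_i}-1)\overline T=1$;
\item $\Sel(\psi_1\cdots\psi_s)=0$.
\end{enumerate}
In case (a) we may take $\chi_0(\fq_i)=1$. In case (b) we may prescribe the class of $\overline\rho(\Fr_{\fq_i})\in\SL_2(\F_p)$.
\end{lem}
\begin{proof}
Adjoin $\mu_{p^m}$ to the coefficients, and let $\varpi=\zeta_{p^m}-1$. Let $\psi$ be the product of the characters chosen so far. Then $\Sel(\psi)[\varpi]=\rH^1_{\mathcal F}(F,\overline T)$, where $\mathcal F$ consists of the inverse images of the local conditions. At finite $v\nmid p$ we have $\dim\mathcal F_v=\dim\rH^0(F_v,\overline T)$.

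By the Greenberg--Wiles formula, the dual Selmer group in $\rH^1(F,\overline T^*(1))$ has the same dimension in case (a), and dimension one more in case (b). If $\Sel(\psi)\neq0$, we can therefore choose non-zero classes $z$ and $z^*$ in the two groups.

Let $V\subset F^\times$ consist of the elements whose valuations are divisible by $p^m$ away from $p\Sigma$ and the primes already chosen. Put $F'=F(\mu_{p^m},V^{1/p^m})$. By class field theory, every further prime $\fq$ splitting in $F'$ carries a character $\psi_\fq$ as in (1) which is also locally trivial at the earlier primes.

Put $F''=F'(\overline T,E[p])$. The classes $z$ and $z^*$ remain non-zero over $F''$. In case (a), $\mathrm{Gal}(F''/F)$ has a central element acting as $-1$. In case (b), $F(\overline T,\mu_p)/F$ has degree prime to $p$, and the abelian $p$-quotients of $\mathrm{Gal}(F''/F(\overline T,\mu_p))$ have only one-dimensional $G_F$-constituents.

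Choose $\tau\in G_{F'}$ as follows. In case (a), $\chi_0(\tau)=1$ and $\overline\rho(\tau)$ is a non-trivial unipotent element. In case (b), $\tau$ acts on $\overline T$ as complex conjugation and $\overline\rho(\tau)$ is prescribed. This is possible because $\SL_2(\F_p)$ is perfect and, in case (b), $F(\overline T)\cap F'=F$.

The values of $z$ on $G_{F''}$ span $\overline T$, and similarly for $z^*$. A group is not the union of two cosets of subgroups of index at least $p$. So Chebotarev's theorem gives a prime $\fq$, with Frobenius in $\tau G_{F''}$, at which both $z$ and $z^*$ are non-zero.

The space $\rH^1(F_\fq,\overline T)$ has dimension two. By global duality, the images in it and in its dual of the two Selmer groups relaxed at $\fq$ annihilate each other. Both contain the unramified line. So relaxing the condition at $\fq$ does not enlarge $\rH^1_{\mathcal F}(F,\overline T)$.

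Replacing $\psi$ by $\psi\psi_\fq$ changes $\mathcal F$ only at $\fq$. The inertia invariants of $W_{\psi\psi_\fq}$ at $\fq$ are $\overline T$, so the new local condition meets the unramified line trivially. Hence the new Selmer group is the kernel of localization at $\fq$ on the old one, and its dimension has dropped by one.
\end{proof}

\subsection{Norm relations and the order of vanishing}
\begin{lem}\label{lem:integral}
Let $\mathfrak m\subset\cO_K$ be an ideal prime to $p$ and to the additive primes of $E$. Let $\mathrm{Cl}_{\mathfrak m}$ be the ray class group. The values $L(E/K,\chi,1)/\Omega_E^+\Omega_E^-$, with only the Euler factors at $\mathfrak m$ removed, define an element of $\Zb[\mathrm{Cl}_{\mathfrak m}]$.
\end{lem}
\begin{proof}
Let $\Theta=\sum b(n)q^n$ be the weight one theta series of the tautological character $\bchi$ of $\mathrm{Cl}_{\mathfrak m}$. Put $N'=N|\mathrm{disc}(K)|\Nm\mathfrak m$. The curve $E$ is semistable at the primes dividing $\mathrm{disc}(K)\Nm\mathfrak m$. Comparing Euler factors, the $L$-function in question is therefore
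$$L^{(N')}(\bchi_\Q\epsilon,2s-1)\sum_n a_n(E)b(n)n^{-s}.$$
By \cite[(2.4)]{Sh}, its value at $1$ is a unit times $\pi^2\langle F,f\rangle$. Here $F=\mathrm{Tr}^{N'}_N(\Theta G_1)$, where $G_1$ is a weight one Eisenstein series with coefficients in $\Zb[\mathrm{Cl}_{\mathfrak m}]$. The form $F$ is integral because $p\nmid N'$.

Since $E[p]$ is irreducible, the denominator of $\langle F,f\rangle/\langle f,f\rangle$ divides the congruence number of $f$. As $p\nmid N$, this number has the same valuation as the modular degree \cite[Theorem 2.1]{ARS}. The modular degree is a unit times $\pi^2\langle f,f\rangle/\Omega_E^+\Omega_E^-$.
\end{proof}

Apply Lemma \ref{lem:kill}.(a) with $m=1$. Put $\fn=\fq_1\cdots\fq_s$. For $\mathfrak d\mid\fn$, let $K(\mathfrak d)$ be the field cut out by the $\psi_i$ with $\fq_i\mid\mathfrak d$, and put $H_{\mathfrak d}=\mathrm{Gal}(K(\mathfrak d)/K)$. Then $H_\fn=\prod_iH_{\fq_i}$. By Lemma \ref{lem:integral} there are elements $\delta_{\mathfrak d}\in\Zb[H_{\mathfrak d}]$ with
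$$\psi(\delta_{\mathfrak d})=L^{(\mathfrak d)}(E/K,\chi_0\psi,1)/\Omega_E^+\Omega_E^-$$
for all characters $\psi$ of $H_{\mathfrak d}$. Let $\mathcal I\subset\Zb[H_\fn]$ be the ideal generated by $p$ and the augmentation ideal. The following argument goes back to Darmon \cite{Da}.

\begin{lem}\label{lem:order}
$\delta_\fn\in\mathcal I^s$.
\end{lem}
\begin{proof}
We show by induction that $\delta_{\mathfrak d}\in\mathcal I^{j}$ if $\mathfrak d$ has $j$ prime factors. Let $\mathrm{pr}_\fq$ be the projection killing $H_\fq$. Then $\prod_{\fq\mid\mathfrak d}(1-\mathrm{pr}_\fq)\delta_{\mathfrak d}\in\mathcal I^j$. Apart from $\delta_{\mathfrak d}$, the terms of this expansion are
$$\pm\,\delta_{\mathfrak d'}\prod_{\fq\mid\mathfrak d/\mathfrak d'}P_\fq,$$
where $\mathfrak d'$ is a proper divisor of $\mathfrak d$ and $P_\fq\in\Z_p[H_{\mathfrak d'}]$ is the Euler factor. Each $P_\fq$ lies in $\mathcal I$ by Lemma \ref{lem:kill}.(2).
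\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $L'=LK(\fn)$, $\Sigma'=\Sigma\cup\{\fq_1,\dots,\fq_s\}$ and $R'=R[H_\fn]$. Assumption \ref{assu} holds for $L'$, and $R'$ is a local factor of $\Zb[\mathrm{Gal}(L'/K)]$. Let $\cL',\theta'\in R'$ be the corresponding elements. By Theorem \ref{thm:div},
$$\cL'=u\,\theta'\qquad\text{for some }u\in R'.$$
We evaluate this at $\chi=\chi_0\psi$, where $\psi=\psi_1\cdots\psi_s$.

Since $\Sel(\psi)=0$, the group $\Sel^{\Sigma'}(T\otimes\chi)$ embeds in $\bigoplus_{v\in\Sigma'}\rH^1(K_v,W_\psi)$. For $v\nmid p$, the local cohomology of $T\otimes\chi\otimes\Q_p$ vanishes, so
$$\rH^1(K_v,W_\psi)\simeq\rH^2(K_v,T\otimes\chi)\simeq(T\otimes\chi)(-1)_{G_{K_v}}.$$
For $v=\fq_i$ this module is the residue field, so its size $\mathrm s$ is $1/(p-1)$. For $v\in\Sigma$, Assumption \ref{assu}.(3) implies that the inertia coinvariants of $T\otimes\chi$ are torsion-free. The size is then $\ord_pP_v(\chi)$, where $P_v(\chi)=L_v(E/K,\chi,1)^{-1}$. Therefore
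$$\ord_p\chi(\cL')=\mathrm s\big(\Sel^{\Sigma'}(T\otimes\chi)\big)\leq\frac s{p-1}+\sum_{v\in\Sigma}\ord_pP_v(\chi)<\infty .$$
On the other hand, $\chi(\theta')=\psi(\delta_\fn)\prod_{v\in\Sigma}P_v(\chi)$. Lemma \ref{lem:order} gives
$$\ord_p\chi(\theta')\geq\frac s{p-1}+\sum_{v\in\Sigma}\ord_pP_v(\chi).$$
Hence $\chi(u)$ is a unit. Since $R'$ is local, $u\in R'^\times$.

Finally, project to $R$. The elements $\cL'$ and $\theta'$ map to $\cL_f\prod_iP_{\fq_i}$ and $\theta\prod_iP_{\fq_i}$. Cancelling these non-zero-divisors gives $\cL_fR=\theta R$. \qed

\begin{rem}
The proof also shows that $\delta_\fn\notin\mathcal I^{s+1}$. This leading term plays the role of the Kurihara number in \cite{KN}, and here its non-vanishing is a conclusion.
\end{rem}

\section{The $p$-part of the Birch and Swinnerton-Dyer formula in rank zero}
We deduce Theorem \ref{thm:bsd}. The usual Selmer group has finite index in $\Sel^\Sigma(E/L)$, and the Euler factors at $\Sigma$ do not vanish at $s=1$. A character $\chi$ occurs in $\Sel^\Sigma(E/L)^\vee\otimes\overline\Q_p$ exactly when it kills the Fitting ideal. So (1) follows from Theorem \ref{thm:main}.

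Suppose that $L(E/L,1)\neq0$. Then $\Sel^\Sigma(E/L)$ is finite. Its dual has a square presentation by \S\ref{ss:complex}, so
$$\ord_p\#\Sel^\Sigma(E/L)=\sum_\chi\ord_p\chi(\theta)=\ord_p\frac{L^\Sigma(E/L,1)}{(\Omega_E^+\Omega_E^-)^{[L:K]}}.$$
The group $E(L)$ is finite, and $E(L)[p]=0$ by Assumption \ref{assu}.(2). Hence the Cassels--Poitou--Tate sequence reads
$$0\to\mathrm{Sha}(E/L)[p^\infty]\to\Sel^\Sigma(E/L)\to\bigoplus_{w\mid\Sigma}\rH^1(L_w,E)[p^\infty]\to0 .$$
By local duality, the term at $w$ has the order of $E(L_w)[p^\infty]$. This is the $p$-part of $c_wL_w(E/L,1)^{-1}$, and the formula in (2) follows.

The field $L$ has $[L:K]$ infinite places, all complex, and each contributes $\Omega_E^+\Omega_E^-$ to the period up to a unit. The discriminant of $L$ is prime to $p$, and a N\'eron differential of $E/\Q$ stays minimal above $p$. So (2) is the $p$-part of the conjectured formula. \qed

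\section{An example}
Let $E=X_0(11)$, $K=\Q(i)$ and $p=13$. We have the following facts:
\begin{itemize}
\item $E$ is semistable with $\Delta_E=-11^5$;
\item the mod $13$ representation is surjective;
\item $a_{13}(E)=4$, which has order $6$ modulo $13$.
\end{itemize}
So Theorems \ref{thm:main} and \ref{thm:bsd} apply to every abelian extension of $\Q(i)$ which is unramified above $13$ with residue degrees there not divisible by $6$. This includes all abelian extensions of odd degree unramified above $13$.

\appendix
\section{The choice of the auxiliary character}\label{app}
This appendix proves Lemma \ref{lem:aux}.

\subsection{Modular symbols of denominator $3^n$}
Related non-vanishing results appear in \cite{Cu}. We give an elementary proof of the case we need. Its first step is the trace argument of Washington \cite{Wa}.

\begin{prop}\label{prop:nonvanishing}
Let $(g,j)=(f,1)$, or let $g$ be as in \S\ref{ss:g} and $j\in\{k-1,k-2\}$. Let $\nu$ be a Dirichlet character of conductor prime to $p$, and $\Sigma$ a finite set of primes not containing $p$. If $n=i!$ with $i$ large, then $\Lambda^\Sigma(g,\nu\eta,j)$ is a unit for every primitive character $\eta$ modulo $3^n$.
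\end{prop}
\begin{proof}
The Euler factors at $r\in\Sigma$ are units for large $n$, since $\eta(r)$ has large order or is zero. So we ignore $\Sigma$. We may also assume that $\nu$ is unramified at $3$.

\emph{The coefficients.} Let $\phi$ be the reduction of the symbol $\phi^\pm$ of the relevant sign. If $g=f$, let $V$ be the trivial representation of $\SL_2(\F_p)$. Otherwise let $V$ be the irreducible representation on the functions of sum zero on $\mathbb{P}^1(\F_p)$.

In the second case, view polynomials as binary forms of degree $k-2$. Modulo $p$, each matrix in $T_p$ sends a form to its value at a point of $\mathbb{P}^1(\F_p)$ times the $(k-2)$-th power of a linear form. Since $a(p)$ is a unit, $\phi$ factors through the functions on $\mathbb{P}^1(\F_p)$ and is non-zero on $V$. In both cases we regard $\phi$ as a non-zero $V^\vee$-valued symbol, and $P=z^{j-1}$ is a non-zero element of $V$.

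If $\nu\neq1$, replace $\phi$ by its twist by $\nu$. This twist is non-zero: twisting it back only removes finitely many Euler factors, so the case $\nu=1$ applies.

Let $\Pi$ be the span of the translates $\phi|\gamma$ with $\gamma\in\SL_2(\Z[1/3])$. It is a smooth representation of the congruence completion $\SL_2(\Q_3)\times\prod_{r\neq3}\SL_2(\Z_r)$. We shall use the following fact.
\begin{enumerate}
\item[$(*)$] Let $\Psi\in\Pi$ and $w\in\mathbb{P}^1(\Q)$. If $\Psi\{w,\gamma w\}(P)=0$ for all $\gamma$ in some congruence subgroup, then $\Psi=0$.
\end{enumerate}
Indeed, $\Psi$ has level prime to $p$, so the elements of $V$ having the property assumed for $P$ form an $\SL_2(\F_p)$-submodule. This submodule is $V$. So $\Psi$ is a boundary symbol for some $\Gamma(M)$ with $p\mid M$. For primes $r\equiv1\pmod M$, the operator $T_r$ acts on it both by $2$ and by $a_r(E)$. By Assumption \ref{assu}.(2), these differ modulo $p$ for some such $r$.

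\emph{The trace argument.} Let $\F$ be a finite field containing $\mu_3$ and the values of $\phi$, and write $\mu_{3^\infty}(\F)=\mu_{3^m}$. Put $q=3^n$. Up to a Gauss sum, which is a unit, $\Lambda(g,\nu\eta,j)$ reduces to
$$\sum_{a\bmod q}\eta(a)^{-1}\phi\{\infty,a/q\}\big((z-a/q)^{j-1}\big).$$
Suppose that this vanishes. Multiply by $\eta(b)$, where $b\equiv1\pmod{3^m}$, and take the trace to $\F$. Only the terms with $a\equiv\pm b\pmod{3^{n-m}}$ survive, and the two signs contribute equally. We obtain a primitive $3^m$-th root of unity $\omega$ such that
\begin{equation}\label{eq:vanish}
\Psi_\omega\{\infty,b/q\}(P)=0\quad\text{for all }b\equiv1\ (\mathrm{mod}\ 3^m)\text{ with }p\mid b,\qquad
\Psi_\omega=\sum_{a\bmod3^m}\omega^a\,\phi\Big|\begin{pmatrix}1&a/3^m\\0&1\end{pmatrix}.
\end{equation}
If the proposition fails, this holds for one $\omega$ and infinitely many $n=i!$. Write $\Psi=\Psi_\omega$.

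\emph{Passing to the limit.} Let $w=x/y$ be a non-zero fraction in lowest terms, with $p\mid x$ and $x\equiv-y\pmod{3^m}$. For $i$ large, $h=(q-1)/xy$ is an integer. The matrix
$$\gamma_i=\begin{pmatrix}1-hxy&hx^2\\-hy^2&1+hxy\end{pmatrix}\in\SL_2(\Z)$$
fixes $w$ and sends $0$ to $b/q$, where $b=hx^2$ is as in \eqref{eq:vanish}. As $i\to\infty$, it tends to $1$ in $\SL_2(\Z_r)$ for $r\neq3$, and to
$$\gamma_w=\begin{pmatrix}2&-w\\w^{-1}&0\end{pmatrix}$$
in $\SL_2(\Z_3)$. Since $\{\infty,b/q\}=\{\infty,w\}+\gamma_i\{w,0\}$, equation \eqref{eq:vanish} gives
$$(\Psi-\Psi|\gamma_w)\{w,0\}(P)=\Psi\{\infty,0\}(P).$$
The right side does not depend on $w$. Moving $w$ by a sufficiently deep congruence subgroup does not change $\Psi|\gamma_w$. So $(*)$ gives $\Psi=\Psi|\gamma_w$.

The vector $\Psi$ is also fixed by the upper unipotent matrices over $\Z_3$. Together with $\gamma_w$ they generate $\SL_2(\Z_3)$. Moreover $\left(\begin{smallmatrix}1&3^{-m}\\0&1\end{smallmatrix}\right)$ multiplies $\Psi$ by $\omega^{-1}\neq1$. This matrix and $\SL_2(\Z_3)$ generate the perfect group $\SL_2(\Q_3)$. Hence $\Psi_\omega=0$.

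\emph{Conclusion.} The symbol $\phi$ is an eigenvector for the diagonal torus of $\SL_2(\Z_3)$ and for $z\mapsto-z$. Since $\Z_3^\times=\pm(\Z_3^\times)^2$, it follows that $\Psi_\omega=0$ for every primitive $\omega$. Summing over $\omega$ shows that $\phi$ is fixed by $\left(\begin{smallmatrix}1&1/3\\0&1\end{smallmatrix}\right)$.

If $3\nmid N$, then $\phi$ is also fixed by $\SL_2(\Z_3)$. If $3\mid N$, its $U_3$-eigenvalue equation now makes it an eigenvector of $\diag(1,3)$. In either case $\phi$ is fixed by $\SL_2(\Q_3)$. Then $\gamma\mapsto\phi\{\infty,\gamma\infty\}$ is a homomorphism from a congruence subgroup of $\SL_2(\Z[1/3])$ to a finite group. By the congruence subgroup property \cite{Se} and $(*)$, we get $\phi=0$. This is a contradiction.
\end{proof}

\subsection{Elliptic units}
We use the specialization at one character of the equivariant Tamagawa number conjecture for abelian extensions of $K$. It is known when $p$ splits in $K$, by \cite{BH}, which builds on work of Rubin and Bley.

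\begin{thm}[Bullach--Hofer]\label{thm:units}
Let $\xi$ be a character of $\mathrm{Gal}(K_Q/K)$ with values in a $p$-adic ring of integers $\cO$. Suppose that its reduction is non-trivial on every decomposition group above $pQ$. Then $\rH^1(\cO_K[1/pQ],\cO(\xi)(1))$ is free of rank one. The submodule generated by $\sum_\fa\vartheta_\fa\otimes\xi(\fa)$ has index $\#\rH^2(\cO_K[1/pQ],\cO(\xi)(1))$.
\end{thm}

\begin{proof}[Proof of Lemma \ref{lem:aux}]
We may take $\Sigma$ to be the set of primes dividing $Q_0$. By Proposition \ref{prop:nonvanishing}, choose $\eta_0$ of $3$-power order and large conductor $3^n$ such that (1) holds for the modulus $3^nQ_0$. Put $\xi=\chi_0\cdot(\eta_0\circ\Nm)$. It has order prime to $p$. For $n$ large it is non-trivial on every decomposition group above $p\Sigma$, so the local $\rH^2$ of $\cO(\xi)(1)$ vanishes there.

Suppose first that $\chi_0=\chi_0^c$. Take $Q=3^nQ_0$ and $\Delta=1$. The field cut out by $\chi_0$ is abelian over $\Q$. By Washington's theorem \cite{Wa}, the $p$-part of the class number is bounded in its cyclotomic $\Z_3$-extension. So for $n$ large the $\xi^{\pm1}$-parts of the class group vanish, and with them the $\rH^2$ of Theorem \ref{thm:units}. Hence $e\neq0$.

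Complex conjugation acts on the rank one module $\rH^1$. It acts trivially, because the logarithm of the absolute value is invariant under $c$ and is non-zero on this module. Thus $e+c(e)=2e\neq0$.

Suppose now that $\chi_0\neq\chi_0^c$. Apply Lemma \ref{lem:kill}.(b) with $m$ so large that $s<p^{m-1}(p-1)$. The values $\eta_0(q_i)$ and $\chi_{0,\Q}(q_i)$ can be fixed in advance, by adjoining their fields to $F''$ in that proof; these are abelian of degree prime to $p$. The two Euler factors at $q_i$ in (1) then vanish modulo $p$ for at most two values of $\mathrm{tr}\,\overline\rho(\Fr_{q_i})$, and we prescribe a different trace. Thus (1) holds for $Q=3^nQ_0q_1\cdots q_s$.

Let $\psi=\psi_1\cdots\psi_s$, let $\Delta$ be its image, and put $\xi'=\xi\cdot(\psi^{-1}\circ\Nm)$. Since $\Sel(\psi)=0$, Poitou--Tate duality embeds $\rH^2(\cO_K[1/pQ],\cO(\xi')(1))$ in the sum of the local terms at the $q_i$. So its size $\mathrm s$ is at most $s/(p^{m-1}(p-1))<1$.

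By Theorem \ref{thm:units}, $\sum_\fa\vartheta_\fa\otimes\xi'(\fa)$ is not divisible by $p$. The values of $\xi$ lie in an unramified extension of $\Z_p$, and $K_Q^\times$ has no $p$-torsion, so this implies $e\neq0$. Finally, the prime-to-$p$ part of $\mathrm{Gal}(K_Q/K)$ acts on $e$ and $c(e)$ through different characters. Hence $e+c(e)\neq0$.
\end{proof}

\end{document}
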